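\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\title{Gaussian codegrees and an improved upper bound\\ on multicolor Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\ab[1]{\lvert #1 \rvert}
\DeclareMathOperator\pr{Pr}

\begin{document}
\maketitle

\begin{abstract}
The Erd\H os--Szekeres bound $\ell^{\ell t}$ on the $\ell$-color Ramsey number of $K_t$ was recently improved by a factor $e^{-\delta t}$, where $\delta$ tends to zero as $\ell$ grows. We show that $\delta$ can be taken to tend to infinity: the Ramsey number is at most $\ell^{(\ell-\varepsilon)t}$ for an absolute constant $\varepsilon>0$ and all large $t$. The new ingredient is a positivity property of the cumulants of Gram matrices, which forces codegrees to be nearly Gaussian.
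\end{abstract}

\section{Introduction}

The Ramsey number $r(t;\ell)$ is the smallest $N$ for which the edges of $K_N$ cannot be colored with $\ell$ colors without creating a monochromatic $K_t$. For two colors, the classical estimates of Erd\H os \cite{Erdos} and of Erd\H os and Szekeres \cite{ErSz} place it between $2^{t/2}$ and $4^t$. The base of the upper bound was first lowered by Campos, Griffiths, Morris and Sahasrabudhe \cite{CGMS}.

With more colors, the central question is how the growth rate depends on $\ell$. The Erd\H os--Szekeres bound is $r(t;\ell)\le \ell^{\ell t}$. In the other direction, following work of Conlon and Ferber \cite{CoFe}, Wigderson \cite{Wigderson}, Sawin \cite{Sawin} and others, Brada\v c \cite{Bradac} proved that $r(t;\ell)=\Omega(2^{(\ell-1)t/2})$. For fixed $t\ge3$, a construction due to OpenAI (see \cite{Steiner}) shows that the growth in $\ell$ is superexponential. However, when $\ell$ is fixed and $t\to\infty$, the rate $r(t;\ell)^{1/t}$ is still only known to lie between $2^{\Omega(\ell)}$ and roughly $\ell^\ell$.

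The first exponential improvement to the upper bound for every $\ell\ge 2$ is due to Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris, Sahasrabudhe and Tiba \cite{Balister}. They found $\delta=\delta(\ell)>0$ such that
\begin{equation}\label{eq:known}
 r(t;\ell)\le e^{-\delta t}\ell^{\ell t}
\end{equation}
for all sufficiently large $t$. Their $\delta$ has order $\ell^{-12}$. This was raised to order $\ell^{-9}(\log\ell)^{-6}$ by Narang and Tang \cite{NaTa}, to $\ell^{-1}(\log \ell)^{-2}$ by Jo \cite{Jo}, and to $(\log\ell)^{-2}$ by Yang and Mao \cite{YaMa}. As $\ell$ grows, each of these bounds the rate by $(1-o(1))\ell^\ell$. In this paper, we improve the rate by a power of $\ell$.

\begin{thm}\label{thm:main}
There is an absolute constant $\varepsilon>0$ such that, for every $\ell\ge2$ and all $t$ sufficiently large in terms of $\ell$,
\[
 r(t;\ell)\le \ell^{(\ell-\varepsilon)t}.
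\]
\end{thm}

Thus \eqref{eq:known} holds with $\delta=\varepsilon\log\ell$. To our knowledge, this is the first proof that $\limsup_t r(t;\ell)^{1/t}=o(\ell^\ell)$. It falls well short of deciding whether the rate is exponential in $\ell$, which remains open. Since we use compactness, we obtain no explicit threshold for $t$.

We follow the book method of \cite{CGMS,Balister}. There, one grows a clique in each color from a common reservoir of vertices, while keeping the common neighborhood of each clique large. Every step requires many pairs of reservoir vertices whose codegree is not much below its expected value in any color. In \cite{Balister} and its refinements, such pairs are found using the fact that the mixed \emph{moments} of Gram matrices are non-negative. We show that, after a regularity partition, the same is true of \emph{cumulants}. The absence of density increments then forces all cumulants beyond the second to be small. Hence the $\ell$ codegrees of a pair behave like a Gaussian vector, and a small-ball estimate supplies an $e^{-O(\ell)}$ fraction of good pairs.

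The positivity of cumulants is related to Welch's inequality \cite{Welch}, and our proof of it uses a formula of Good \cite{Good}. The algorithm that builds the cliques is a modification of that in \cite{Balister}. The final deduction, with a multinomial potential and a different target size for each color, is that of Yang and Mao \cite{YaMa}.

\section{Proof of Theorem \ref{thm:main}}

All logarithms are natural, and we write $a^+=\max\{a,0\}$ and $a^-=(-a)^+$. We use the usual notation $\ab\alpha$, $\alpha!$ and $z^\alpha$ for multi-indices $\alpha\in\mathbb Z_{\ge0}^\ell$. The \emph{cumulants} $\kappa_\alpha(\mu)$ of a probability measure $\mu$ on $\R^\ell$ with finite moments are defined by the identity of formal power series
\begin{equation}\label{eq:cumulants}
 \sum_\alpha\frac{\xi^\alpha}{\alpha!}\int z^\alpha\,d\mu(z)=\exp\Bigg(\sum_{\alpha\ne0}\kappa_\alpha(\mu)\frac{\xi^\alpha}{\alpha!}\Bigg).
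\end{equation}
Those of order one and two are the means and covariances, and those of order at least two are unchanged by translating $\mu$.

A \emph{Gram system} on a finite non-empty set $X$ is a tuple $Z=(Z_1,\dots,Z_\ell)$ of functions $Z_c(x,x')=\langle\phi_c(x),\phi_c(x')\rangle$, where each $\phi_c$ maps $X$ to a real inner product space. We regard $Z$ as a random vector by choosing $x,x'\in X$ uniformly and independently. We call $Z$ \emph{$t$-tame} if the average of each $Z_c$ over $P\times Q$ is at least $-1$ whenever $P,Q\subseteq X$ both have size at least $\ab X/t$.

\begin{lem}\label{lem:cumulants}
Fix $\ell$, let $t_n\to\infty$, and let $Z^{(n)}$ be a $t_n$-tame Gram system for each $n$. Suppose that $\sup_n\E\ab{Z^{(n)}_c}^k<\infty$ for all $c$ and $k$. Then there is a random probability measure $\mu$ on $\R^\ell$ such that a subsequence of $Z^{(n)}$ converges in distribution to $\E\mu$, every coordinate of $\mu$ almost surely has mean at least $-1$, and
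\begin{equation}\label{eq:positive}
 \E\big[\kappa_{\alpha_1}(\mu)\cdots\kappa_{\alpha_k}(\mu)\big]\ge0
\end{equation}
for all non-zero multi-indices $\alpha_1,\dots,\alpha_k$.
\end{lem}

\begin{proof}
Consider one of the systems $Z=Z^{(n)}$, on a set $X$. For non-empty $P,Q\subseteq X$, let $\mu_{P,Q}$ be the distribution of $Z$ on $P\times Q$. Given $\alpha\neq0$, put $j=\ab\alpha$ and $\zeta=e^{2\pi i/j}$. Choose $x_1,\dots,x_j\in P$ and $x_1',\dots,x_j'\in Q$ uniformly and independently, and define
\[
 S=\sum_{a,b=1}^j\zeta^{a-b}Z(x_a,x_b')\in\mathbb C^\ell,\qquad \kappa^*_\alpha(P,Q)=j^{-2}\,\E S^\alpha.
\]
The coordinate $S_c$ is the Hermitian inner product of $\sum_a\zeta^a\phi_c(x_a)$ and $\sum_b\zeta^b\phi_c(x_b')$. Therefore $\kappa_\alpha^*(P,Q)=\langle T_\alpha(P),T_\alpha(Q)\rangle$, where
\[
 T_\alpha(P)=\frac1j\,\E\bigotimes_{c}\Big(\sum_a\zeta^a\phi_c(x_a)\Big)^{\otimes\alpha_c}.
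\]
In particular, if $P$ and $Q$ are independent, identically distributed random sets, then
\begin{equation}\label{eq:star}
 \E\big[\kappa^*_{\alpha_1}(P,Q)\cdots\kappa^*_{\alpha_k}(P,Q)\big]=\big\lVert\E\, T_{\alpha_1}(P)\otimes\dots\otimes T_{\alpha_k}(P)\big\rVert^2\ge0.
\end{equation}

If the $j^2$ vectors $Z(x_a,x'_b)$ were independent, the cumulant of $S$ of index $\beta$ would be $\kappa_\beta(\mu_{P,Q})\sum_{a,b}\zeta^{(a-b)\ab\beta}$. This vanishes for $0<\ab\beta<j$, so the moment $\E S^\alpha$ would equal the cumulant $j^2\kappa_\alpha(\mu_{P,Q})$. Said differently, $\kappa^*_\alpha(P,Q)$ is a fixed linear combination of terms
\begin{equation}\label{eq:count}
 \E\prod_{a,b}Z(x_a,x_b')^{\beta_{ab}},
\end{equation}
and replacing each of them by $\prod_{a,b}\E Z(x_a,x_b')^{\beta_{ab}}$ turns it into $\kappa_\alpha(\mu_{P,Q})$.

Given a partition of $X$, let $P$ and $Q$ be the parts containing two independent uniform elements. We claim that for all $J$ and $\eta>0$ there is an $M$, independent of $n$, and an equitable partition of $X$ into at most $M$ parts, such that
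\begin{equation}\label{eq:close}
 \E\ab{\kappa_\alpha^*(P,Q)-\kappa_\alpha(\mu_{P,Q})}\le\eta\qquad\text{for all }0<\ab\alpha\le J.
\end{equation}
Indeed, when $P$ and $Q$ are random, each $Z(x_a,x_b')$ is distributed as $Z$. By H\"older's inequality and the moment bounds, we may therefore truncate and round $Z$ so that it takes boundedly many bounded values, changing both terms in \eqref{eq:close} by at most $\eta/3$ in $L^1$, whatever the partition. View these values as edge colors and apply the multicolor form of Szemer\'edi's regularity lemma \cite{KoSi}. It gives an equitable partition with boundedly many parts in which $(P,Q)$ is $\eta'$-regular in every color with probability at least $1-\eta'$, for any prescribed $\eta'>0$. On such a pair, the counting lemma shows that \eqref{eq:count} differs from the product of the expectations by an amount tending to zero with $\eta'$. This proves the claim. (If $X$ is too small for the regularity lemma, use singletons, for which the difference in \eqref{eq:close} is zero.)

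Now let $J\to\infty$ and $\eta\to0$ with $n$, so slowly that $M\le t_n/2$ for large $n$. The random measures $\mu_n=\mu_{P,Q}$ then have all coordinate means at least $-1$, and $\E\mu_n$ is the distribution of $Z^{(n)}$. They are tight, so a subsequence converges in distribution to a random probability measure $\mu$. By the moment bounds and truncation, the moments of $\mu_n$, and hence its cumulants, converge jointly in distribution to those of $\mu$. Finally, both terms in \eqref{eq:close} are bounded in every $L^k$, uniformly in $n$. Thus we may pass to the limit in \eqref{eq:star} to obtain \eqref{eq:positive}.
\end{proof}

We use this to prove our replacement for the geometric lemma of \cite{Balister}.

\begin{lem}\label{lem:small-ball}
There is an absolute constant $C\ge2$ with the following property. Let $\ell\ge2$, put $R=C\ell$ and $\lambda=10^7R$, and let $t$ be sufficiently large in terms of $\ell$. Suppose that $Z$ is a $t$-tame Gram system such that $\ab{Z_c}\le t^2$ for all $c$, and
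\begin{equation}\label{eq:tail}
 \pr\Big(\sum_c(Z_c-\lambda)^+>a\Big)\le e^{-2Ra}\qquad\text{for all }0\le a\le\sqrt t.
\end{equation}
Then $\pr(Z_c>-2\text{ for all }c)\ge e^{-R}$.
\end{lem}

\begin{proof}
Write $V=10^7$. In this proof, implicit constants are absolute and do not depend on $C$, which we take sufficiently large.

Suppose that for some $\ell$ there are counterexamples with $t\to\infty$. By \eqref{eq:tail} and the bound $\ab{Z_c}\le t^2$, each moment of $Z_c^+$ is bounded along this sequence. For odd $k$ we have $\E Z_c^k=\lVert\E\phi_c^{\otimes k}\rVert^2\ge0$, and so $\E(Z_c^-)^k\le\E(Z_c^+)^k$. Hence Lemma \ref{lem:cumulants} applies. Let $\mu$ be the resulting random measure, write $\kappa_\alpha=\kappa_\alpha(\mu)$, and from now on let $Z$ have distribution $\E\mu$. Since the events in question are open, $Z$ satisfies \eqref{eq:tail} for all $a\ge0$, and $\pr(Z_c>-2\text{ for all }c)\le e^{-R}$. We will contradict the last inequality.

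\medskip\noindent\emph{Bounding the cumulants.}
Let $D\subseteq[\ell]$ and $Z_D=\sum_{c\in D}Z_c$. By \eqref{eq:tail}, we have $\E e^{RZ_D}\le2e^{VR^2\ab D}$. The mixed moments of $Z$ are non-negative by \eqref{eq:cumulants} and \eqref{eq:positive}. Thus $\E\sinh(RZ_D^-)\le\E\sinh(RZ_D^+)<\infty$, which justifies expanding $\E e^{RZ_D}$ in moments. Using \eqref{eq:cumulants} again,
\[
 \sum_{k\ge0}\frac1{k!}\sum_{\alpha_1,\dots,\alpha_k}\E\prod_{m=1}^k\frac{\kappa_{\alpha_m}R^{\ab{\alpha_m}}}{\alpha_m!}=\E e^{RZ_D}\le2e^{VR^2\ab D},
\]
where the $\alpha_m$ range over non-zero multi-indices supported on $D$. Every term on the left is non-negative. Consequently, if $U=\sum_\alpha\sigma_\alpha\kappa_\alpha R^{\ab\alpha}/\alpha!$ is a finite sum over such multi-indices, with fixed coefficients $\sigma_\alpha\in[-1,1]$, then the left-hand side dominates $\E\cosh U$ term by term. This gives
\begin{equation}\label{eq:master}
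 \E e^{\ab U}\le4e^{VR^2\ab D}.
\end{equation}

Let $\Sigma$ be the covariance matrix of $\mu$. We first apply \eqref{eq:master} with $D=\{c\}$ and $U=R^2\Sigma_{cc}/2$, and then with $D=[\ell]$ and each of the at most $2^{\ell^3}$ choices of signs for the cumulants of order three. By Markov's inequality, with probability at least $3/4$,
\begin{equation}\label{eq:low}
 \Sigma_{cc}\le4V\ \text{ for all }c,\qquad\sum_{\ab\alpha=3}\frac{\ab{\kappa_\alpha}}{\alpha!}\le\frac{\ell^3+2VR^2\ell}{R^3}=O(1/C).
\end{equation}

Next, let $L=R^{1/5}$ and $k_j(\xi)=\sum_{\ab\alpha=j}\kappa_\alpha\xi^\alpha/\alpha!$. Call $\xi\in[-L,L]^\ell$ \emph{good} if
\[
 \ab{k_j(\xi)}\le(L/R)^j(2VR^2\ell+j)\qquad\text{for all }j\ge4.
\]
Applying \eqref{eq:master} to $U=(R/L)^jk_j(\xi)$ and summing over $j$, we see that each fixed $\xi$ is good with probability at least $1-e^{-R^2}$. For good $\xi$ we have $\sum_{j\ge4}2^j\ab{k_j(\xi)}=O(L^4\ell/R^2)=O(R^{-1/5})$. Let $\mu'$ be the translate of $\mu$ with mean zero. By \eqref{eq:cumulants}, the exponential generating series of the moments of $\xi\cdot z$ under $\mu'$ has radius of convergence at least $2$. Hence, for good $\xi$,
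\begin{equation}\label{eq:char}
 \widehat{\mu'}(\xi):=\int e^{i\xi\cdot z}\,d\mu'(z)=\exp\big(-k_2(\xi)-ik_3(\xi)+O(R^{-1/5})\big).
\end{equation}

\medskip\noindent\emph{A test function.}
Fix a smooth even function $\chi\ge0$, supported in $[-\frac12,\frac12]$, with $\chi(0)>0$ and with Fourier transform $\widehat\chi\ge0$; for instance, convolve an even bump function with itself. Let $\rho$ be the probability measure on $[-L,L]$ with density proportional to $\widehat\chi(\eta)\chi(\eta/L)$. The normalizing integral is $\Omega(1)$, so $\int\ab\eta^3d\rho=O(1)$. Its characteristic function $w(z)=\int e^{i\eta z}d\rho(\eta)$ is a bounded positive multiple of $\int\chi(y)L\widehat\chi(L(z+y))\,dy$. Since $\widehat\chi$ decays faster than any power,
\begin{equation}\label{eq:window}
 0\le w\le1,\qquad w(z)=O(L^{-5})=O(1/R)\ \text{ for }\ab z\ge1.
\end{equation}
Let $\rho_0=\rho^{\otimes\ell}$, and for $c\in[\ell]$ let $\rho_c$ be obtained from $\rho_0$ by setting the $c$th coordinate to zero. By Fubini's theorem and Markov's inequality, with probability at least $3/4$, the points that are not good have measure at most $4(\ell+1)e^{-R^2}\le e^{-R}$ under each of $\rho_0,\dots,\rho_\ell$. Fix an outcome $\mu$ for which this and \eqref{eq:low} both hold. Such outcomes have probability at least $1/2$.

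\medskip\noindent\emph{Comparison with a Gaussian.}
For $0\le c\le\ell$, let $A_c=\int e^{-k_2}d\rho_c$. As $k_2(\xi)=\frac12\xi^{\mathsf T}\Sigma\xi$, Jensen's inequality and \eqref{eq:low} give $A_0\ge e^{-O(\ell)}$. In particular, $A_0\ge100e^{-R}$.

Let $G$ be a centered Gaussian vector with covariance $\Sigma$, and let $e_c$ be the $c$th unit vector. For $c\in[\ell]$, consider
\[
 \psi_c(\eta)=\int e^{-k_2(\xi+\eta e_c)}\,d\rho_c(\xi)=\E\Big[e^{i\eta G_c}\prod_{c'\ne c}w(G_{c'})\Big].
\]
The second expression shows that $\psi_c(\eta)\le\psi_c(0)=A_c$. Pairing $\xi$ with $-\xi$ in the first shows that $\psi_c(\eta)\ge e^{-\Sigma_{cc}\eta^2/2}A_c$. Therefore $A_0=\int\psi_c\,d\rho=\Omega(A_c)$, and
\[
 \int\ab{\xi_c}^3e^{-k_2}\,d\rho_0=\int\ab\eta^3\psi_c(\eta)\,d\rho(\eta)=O(A_0).
\]
By the AM--GM inequality, the same bound holds with $\ab{\xi^\alpha}$ in place of $\ab{\xi_c}^3$ whenever $\ab\alpha=3$. Thus \eqref{eq:low} yields $\int\ab{k_3}e^{-k_2}d\rho_0=O(A_0/C)$. Combining this with \eqref{eq:char}, we find that
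\[
 \int\prod_cw(z_c)\,d\mu'=\int\widehat{\mu'}\,d\rho_0\ge A_0-O\big(C^{-1}+R^{-1/5}\big)A_0-2e^{-R}\ge\frac{A_0}2,
\]
whereas for each $c\in[\ell]$,
\[
 \int\prod_{c'\ne c}w(z_{c'})\,d\mu'=\int\widehat{\mu'}\,d\rho_c\le2A_c+e^{-R}=O(A_0).
\]
By \eqref{eq:window}, the points with $\ab{z_c}\ge1$ contribute only $O(A_0/R)$ to the former integral. Hence
\[
 \mu'\big((-1,1)^\ell\big)\ge\frac{A_0}2-O\Big(\frac{\ell A_0}R\Big)\ge\frac{A_0}4\ge25e^{-R}.
\]
Since the means of $\mu$ are at least $-1$, it follows that $\mu((-2,\infty)^\ell)\ge25e^{-R}$. This holds with probability at least $1/2$, giving the desired contradiction.
\end{proof}

We now keep $C$, $R$ and $\lambda$ as in Lemma \ref{lem:small-ball}, and set
\[
 \gamma=\frac{400\log\ell}{\lambda}=\frac{400}{10^7C}\cdot\frac{\log\ell}\ell.
\]
In an edge-colored complete graph, $N_c(x)$ denotes the set of neighbors of $x$ in color $c$.

\begin{thm}\label{thm:book}
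Let $\ell\ge2$, let $t$ be sufficiently large, and consider an $\ell$-coloring of the complete graph on a set $W$. Let $s_1,\dots,s_\ell$ be positive integers, let $I\subseteq[\ell]$, and let $X\subseteq W$ satisfy
\[
 \ab X\ge\exp\Big(100R\sum_cs_c\Big).
\]
Suppose that for each $c\in I$ we have $\gamma t\le s_c\le t$, and $\ab{N_c(x)}\ge p_c\ab W$ for all $x\in X$, where $p_c\ge\ell^{-3}$. Then for some color $c$ there is a clique of order $s_c$ in color $c$ which, if $c\in I$, has at least $(e^{-\gamma}p_c)^{s_c}\ab W$ common neighbors in color $c$.
\end{thm}

\begin{rem}
Each clique vertex costs the reservoir $X$ a factor $e^{O(\ell)}$. A reservoir of size $\ell^{\ell t/2}$ can therefore afford $\sum_cs_c$ of order $t\log\ell$, which is the saving in Theorem \ref{thm:main}.
\end{rem}

\begin{proof}
In this proof, $\ell$ is fixed and all asymptotic notation refers to $t\to\infty$. For $c\in I$, define the decreasing function
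\[
 q_c(u)=p_c\exp\Big(\frac{\gamma s_c}u-2\gamma\Big).
\]
We maintain a shrinking reservoir $X$ and, for each color $c$, a clique $B_c$ of color $c$ that is completely joined to $X$ in color $c$. For $c\in I$, we also maintain a probability measure $\nu_c$ supported on the common color-$c$ neighborhood of $B_c$, and a real number $0<u_c\le s_c/2+\ab{B_c}/6$, such that
\begin{equation}\label{eq:invariant}
 \nu_c(N_c(x))\ge q_c(u_c)\qquad\text{for all }x\in X.
\end{equation}
Note that shrinking $X$ preserves \eqref{eq:invariant}. Initially $B_c$ is empty, $\nu_c$ is uniform on $W$, and $u_c=s_c/2$. We stop as soon as $\ab{B_c}=s_c$ for some $c$.

Throughout, $u_c\le2s_c/3$, and so $q_c(u_c)\ge e^{-\gamma/2}p_c\ge\ell^{-4}$. Since \eqref{eq:invariant} forces $q_c(u_c)\le1$, we also have $u_c=\Theta(t)$. Therefore $\theta_c:=\gamma s_c/u_c^2=\Theta(1/t)$, and
\begin{equation}\label{eq:derivative}
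 q_c(u_c-h)=q_c(u_c)\big(1+(1+o(1))\theta_ch\big)\qquad\text{uniformly for }\ab h\le\sqrt t.
\end{equation}
For $c\in I$ and $x\in X$, let $f_{c,x}=\mathbf 1_{N_c(x)}/\nu_c(N_c(x))$, a function with $\nu_c$-mean $1$ and values in $[0,\ell^4]$. Define a Gram system on the current reservoir by
\[
 Z_c(x,x')=\frac{20}{\theta_c}\int(f_{c,x}-1)(f_{c,x'}-1)\,d\nu_c
\]
for $c\in I$, and $Z_c=0$ for $c\notin I$. Then $\ab{Z_c}=O(t)\le t^2$. Conditioning $\nu_c$ on $N_c(x)$ multiplies its largest atom by at most $1/q_c(u_c)$, and
\begin{equation}\label{eq:condition}
 \nu_c\big(N_c(x')\mid N_c(x)\big)=\nu_c(N_c(x'))\Big(1+\frac{\theta_c}{20}Z_c(x,x')\Big).
\end{equation}
At each stage, we make the first of the following three moves that applies.

\medskip\noindent\emph{Move 1.}
For $P\subseteq X$, let $g_{c,P}$ be the average of $f_{c,x}-1$ over $x\in P$. Suppose that there are $c\in I$ and $P$ with $\ab P\ge\ab X/t$ for which the set $Y=\{y:g_{c,P}(y)>2t^{-2/3}\}$ has $\nu_c(Y)\ge t^{-2}$. Since $f_{c,x}\le\ell^4$, at least a fraction $\ell^{-4}t^{-2/3}\ge1/t$ of the vertices $x\in P$ satisfy
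\[
 \nu_c(N_c(x)\mid Y)\ge(1+t^{-2/3})\,\nu_c(N_c(x)).
\]
We replace $X$ by the set of these vertices, condition $\nu_c$ on $Y$, and decrease $u_c$ by $t^{1/4}$. By \eqref{eq:derivative}, this preserves \eqref{eq:invariant}. The reservoir shrinks, and the largest atom of $\nu_c$ grows, by a factor of at most $t^2$.

If this move does not apply, then $Z$ is $t$-tame. Indeed, let $c\in I$ and $\ab P,\ab Q\ge\ab X/t$. As $g_{c,Q}$ has mean zero, $\int g_{c,Q}^-\,d\nu_c=\int g_{c,Q}^+\,d\nu_c=O(t^{-2/3})$. Hence $\int g_{c,P}^+\,g_{c,Q}^-\,d\nu_c=O(t^{-4/3})$, and likewise with $P$ and $Q$ exchanged. The average of $Z_c$ over $P\times Q$ is therefore at least $-O(t^{-1/3})\ge-1$.

\medskip\noindent\emph{Move 2.}
Suppose that \eqref{eq:tail} fails for some $0\le a\le\sqrt t$, and let $n=\lfloor a\rfloor+1$. For each pair in the event in \eqref{eq:tail}, choose integers $0\le n_c\le\lceil(Z_c-\lambda)^+\rceil$ with sum $n$. Whenever $n_c\ge1$, we have $c\in I$ and $Z_c\ge\lambda+n_c-1\ge\max\{\lambda,n_c\}$. There are at most $\ell^n\le e^{Rn}$ possible vectors $(n_c)$. By averaging, we find one such vector, a vertex $x\in X$, and a set $X'\subseteq X$ with $\ab{X'}\ge e^{-3Rn}\ab X$, such that
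\[
 Z_c(x,x')\ge40h_c,\qquad\text{where }h_c=\max\{\lambda,n_c\}/40,
\]
for all $x'\in X'$ and all $c$ with $n_c\ge1$. We replace $X$ by $X'$. For each of these colors $c$, we condition $\nu_c$ on $N_c(x)$ and decrease $u_c$ by $h_c$. By \eqref{eq:derivative} and \eqref{eq:condition}, this preserves \eqref{eq:invariant}. The reservoir shrinks by a factor of at most $\exp(120R\sum h_c)$, and the largest atom of each affected measure grows by a factor of at most $\ell^4$.

\medskip\noindent\emph{Move 3.}
Otherwise, Lemma \ref{lem:small-ball} applies. Thus there is some $x\in X$ such that at least $e^{-R}\ab X$ vertices $x'\in X$ satisfy $Z_c(x,x')>-2$ for every $c$. Provided that $\ab X\ge2e^R$, at least $(e^{-R}\ab X-1)/\ell\ge e^{-2R}\ab X$ of them are joined to $x$ in the same color $c$. We replace $X$ by the set of these vertices and add $x$ to $B_c$. If $c\in I$, we also condition $\nu_c$ on $N_c(x)$ and increase $u_c$ by $1/6$. The factor in \eqref{eq:condition} is at least $1-\theta_c/10$, so \eqref{eq:invariant} is again preserved.

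\medskip
It remains to add up the costs. Each $u_c$ starts at $s_c/2$, increases by at most $s_c/6$ in total, and stays positive. Its total decrease is therefore at most $2s_c/3$. Hence Move 1 is made $O(t^{3/4})$ times, and Move 2 affects color $c$ at most $27s_c/\lambda$ times. Over the whole process, $\log\ab X$ decreases by at most $80R\sum_c s_c$ through Move 2, and by at most $2R\sum_c s_c$ through Move 3. Move 1 contributes $o(t)$, and occurs only if $\sum_cs_c\ge\gamma t$. Thus $\ab X\ge2e^R$ at all times, and the process ends with $\ab{B_c}=s_c$ for some $c$.

If $c\in I$, then the largest atom of $\nu_c$ at the end is at most
\[
 \frac1{\ab W}\,\big(e^{-\gamma/2}p_c\big)^{-s_c}\exp\Big(\frac{108s_c\log\ell}\lambda+o(t)\Big)\le\frac{(e^{-\gamma}p_c)^{-s_c}}{\ab W}.
\]
As $\nu_c$ is supported on the common color-$c$ neighborhood of $B_c$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
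By \eqref{eq:known}, any bounded range of $\ell$ can be handled by decreasing $\varepsilon$, so we assume that $\ell\ge10^7C$. For $b\in[t]^\ell$, write $\ab b=\sum_cb_c$ and $M(b)=\ab b!/\prod_cb_c!$. The Erd\H os--Szekeres theorem \cite{ErSz} implies that every $\ell$-coloring of a complete graph on at least $M(b)$ vertices contains, for some $c$, a clique of order $b_c$ in color $c$.

Suppose that some $\ell$-coloring of $K_N$ has no monochromatic $K_t$, where $N\ge\ell^{\ell t}e^{-\gamma\ell t/10}$. Call a pair $(W,b)$, consisting of a vertex set $W$ and a vector $b\in[t]^\ell$, \emph{admissible} if $W$ contains no clique of order $b_c$ in color $c$ for any $c$, and
\[
 \ab W\ge M(b)\,e^{-\gamma(\ab b-0.9\ell t)}.
\]
The whole vertex set is admissible with $b=(t,\dots,t)$, so we may choose an admissible pair with $\ab b$ minimal. By the Erd\H os--Szekeres theorem, $\ab b>0.9\ell t$. The weights $\pi_c=b_c/\ab b$ are thus at most $1/(0.9\ell)$, and the standard estimate $M(b)\ge(\ab b+1)^{-\ell}\prod_c\pi_c^{-b_c}$ gives $\ab W\ge\ell^{3\ell t/4}$.

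Consider a clique of order $j\ge1$ and color $c$ in $W$, so that $j<b_c$, and let $W'$ be its common color-$c$ neighborhood in $W$. By minimality, $(W',b-je_c)$ is not admissible. Therefore
\begin{equation}\label{eq:minimal}
 \frac{\ab{W'}}{\ab W}<e^{\gamma j}\prod_{m=0}^{j-1}\frac{b_c-m}{\ab b-m}\le\pi_c^j\exp\Big(\gamma j-\frac{j(j-1)}{3b_c}\Big),
\end{equation}
where we used $\frac{1-m/b_c}{1-m/\ab b}\le1-\frac m{b_c}+\frac m{\ab b}$ and $b_c\le\ab b/3$.

For $x\in W$, let $d_c(x)=\ab{N_c(x)\cap W}/\ab W$. The case $j=1$ of \eqref{eq:minimal} says that $d_c(x)<e^\gamma\pi_c$. Since $\sum_cd_c(x)=1-1/\ab W$, it follows that $\sum_c(\pi_c-d_c(x))^+\le2\gamma$. The vector with entries
\[
 z_c=\big\lceil\,\ab b\,(\pi_c-d_c(x))^+\big\rceil
\]
takes at most $(t+1)^\ell$ values, so it is constant on some $X\subseteq W$ with $\ab X\ge\ell^{\ell t/2}$. Its value there satisfies $\sum_cz_c\le2\gamma\ell t+\ell$. Define
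\[
 s_c=20\big(\lceil\gamma t\rceil+z_c\big),\qquad I=\{c:s_c<b_c\},\qquad p_c=\pi_c\Big(1-\frac{z_c}{b_c}\Big).
\]
For $c\in I$, we have $\gamma t\le s_c\le t$, and $d_c(x)\ge p_c\ge19\gamma/\ell\ge\ell^{-3}$ for all $x\in X$. Moreover, $\sum_cs_c\le100\gamma\ell t$, and so
\[
 100R\sum_cs_c\le10^4R\gamma\ell t=0.4\,\ell t\log\ell\le\log\ab X.
\]

We may therefore apply Theorem \ref{thm:book} inside $W$, obtaining a clique of order $s_c$ in some color $c$. By admissibility, $c\in I$. Since $p_c\ge\pi_ce^{-2z_c/b_c}$, the common color-$c$ neighborhood $W'$ of this clique satisfies
\[
 \frac{\ab{W'}}{\ab W}\ge\pi_c^{s_c}\exp\Big(-s_c\Big(\gamma+\frac{2z_c}{b_c}\Big)\Big).
\]
Comparing with \eqref{eq:minimal} gives $s_c-1<6(\gamma b_c+z_c)$, which contradicts the definition of $s_c$. We conclude that
\[
 r(t;\ell)\le\big\lceil\ell^{\ell t}e^{-\gamma\ell t/10}\big\rceil=\big\lceil\ell^{(\ell-40/(10^7C))t}\big\rceil,
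\]
and the theorem follows.
\end{proof}

The probability $e^{-O(\ell)}$ in Lemma \ref{lem:small-ball} has the correct order in the exponent. To see this, take $X=(\{-1,1\}^d)^\ell$ and $Z_c(x,x')=\langle x_c,x'_c\rangle/\sqrt d$, whose coordinates converge to independent standard Gaussians as $d\to\infty$. This suggests, though it does not prove, that taking $\delta$ much larger than $\log\ell$ in \eqref{eq:known} will require an argument that does not control all $\ell$ codegrees at every step.

\end{document}
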